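\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.06in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\BZ}{\mathbf Z}
\newcommand{\BQ}{\mathbf Q}
\newcommand{\BR}{\mathbf R}
\newcommand{\BC}{\mathbf C}
\newcommand{\BP}{\mathbf P}
\newcommand{\DD}{\mathscr D}
\newcommand{\VV}{\mathscr V}
\newcommand{\HD}{H_{\mathcal D}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\SO}{\mathrm{SO}}

\begin{document}
\title[Hodge loci in Deligne cohomology]{A Gross--Kohnen--Zagier theorem for the Hodge loci of an arbitrary variation of Hodge structure}
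\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a polarized integral variation of Hodge structure of even weight on a smooth quasi-projective complex variety. The loci where it acquires Hodge classes with a given Gram matrix carry virtual cycle classes. We prove that these classes are the Fourier coefficients of a Siegel modular form with values in Deligne--Beilinson cohomology. Thus the modularity theorems of Kudla--Millson and Garcia, which concern Betti classes, also hold for Abel--Jacobi invariants. We make no assumption on the Hodge numbers, the monodromy, the cohomology of the base, or the dimension of the loci. For divisors this is the theorem of Gross--Kohnen--Zagier and Borcherds. In higher codimension it applies to Noether--Lefschetz loci of families of any dimension, to unitary Shimura varieties of any signature, and to homomorphisms between abelian schemes. In genus one the result is integral, up to a constant independent of the base.
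\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article shows that the Abel--Jacobi invariants of Hodge loci satisfy all the linear relations that hold among Fourier coefficients of modular forms.

\subsection{An illustration in a simple case}
Let $B$ be a smooth projective surface. Suppose it carries a polarized variation of Hodge structure with Hodge numbers $(2,20,2)$ on an even unimodular lattice. For $n>0$, the pairs $(b,x)$, where $x$ is an integral Hodge class at $b\in B$ with $x^2=2n$, define a zero-cycle $Z(n)$ on $B$. Put $Z(0)=c_2(H^{0,2})$.

By Kudla--Millson \cite{KM}, $\sum\deg Z(n)q^n$ is a modular form of weight $12$. Hence
\[Z(2)+24\,Z(1)-196560\,Z(0)\]
has degree zero, and defines a point of the Albanese variety of $B$. Betti cohomology gives no information about this point. We prove that it is torsion, of order bounded independently of $B$.

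The model for this statement is the theorem of Gross--Kohnen--Zagier \cite{GKZ} on Heegner points in the Jacobian of a modular curve. In the present example, however, $B$ has no Hecke correspondences, and the cycles are not divisors, so Borcherds products are not available either.

\subsection{Statement of the main results}
Let $L$ be an even lattice of rank $m$, with bilinear form $(\ ,\ )$ and $Q(x)=(x,x)/2$. Let $B$ be a smooth quasi-projective complex variety of dimension $d$. A \emph{variation of type $L$} on $B$ is an integral variation of Hodge structure of weight zero with fiber $L$, polarized by $(\ ,\ )$, whose monodromy is trivial on $L^\vee/L$. We take $Q$ to be positive on real classes of type $(0,0)$. Every polarized integral variation of even weight is of this form after a Tate twist, a rescaling and a finite \'etale cover.

Let $\VV$ be the flat bundle and $F^\bullet$ its Hodge filtration. Put
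\[N=\VV/F^0=(F^1)^\vee,\qquad h=\operatorname{rank}N,\]
and assume $h\geq1$. A local flat section $x$ gives a holomorphic section $\sigma_x$ of $N$. For real $x$, it vanishes exactly where $x$ has type $(0,0)$.

Let $T$ be a symmetric rational $g\times g$ matrix and $\mu\in(L^\vee/L)^g$. Consider the tuples $x\in\mu+L^g$ with $\frac12((x_i,x_j))=T$ and $\sigma_x=0$. They form a scheme finite over $B$, which has a virtual class
\[Z(T,\mu)\in\CH^{gh}(B)\]
(Section \ref{loci}). When the scheme has the expected dimension, this is the image of its fundamental cycle. Let
\[\cl:\CH^k(B)\to\HD^{2k}(B,\BZ(k))\]
be the cycle class in Deligne--Beilinson cohomology. For projective $B$, the target is an extension of the group of integral Hodge classes by the Griffiths intermediate Jacobian. Let $\rho_{L,g}$ be the Weil representation of $\mathrm{Mp}_{2g}(\BZ)$ on $\BC[(L^\vee/L)^g]$, with standard basis $\mathfrak e_\mu$.

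\begin{theorem}\label{main}
For every variation of type $L$ on $B$, every $g\geq1$ and every $\BQ$-linear map $\ell:\HD^{2gh}(B,\BQ(gh))\to\BC$, the series
\[\sum_{T\geq0}\sum_\mu\ell\big(\cl\,Z(T,\mu)\big)\,q^T\mathfrak e_\mu\]
is a holomorphic Siegel modular form of genus $g$, weight $m/2$ and type $\rho_{L,g}$.
\end{theorem}

Convergence is part of the assertion, since the Deligne group usually has uncountable dimension. We deduce Theorem \ref{main} from an integral statement in genus one.

\begin{theorem}\label{integral}
There is an integer $e>0$, depending only on $L$ and the Hodge numbers, with the following property. Let $f=\sum c(n,\mu)q^n\mathfrak e_\mu^*$ be a weakly holomorphic modular form of weight $2-m/2$ and type $\rho_{L,1}^*$, with integer coefficients. Then
\[e\sum_{n\geq0}\sum_\mu c(-n,\mu)\,\cl\,Z(n,\mu)=0\quad\text{in }\HD^{2h}(B,\BZ(h)).\]
\end{theorem}

\subsection{Some ideas of the proof}
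Roughly, a cycle of codimension $h$ has trivial Deligne class if it is the residue of a closed $(2h-1)$-form which lies in $F^h$ and has integral periods. For $h=1$, this form is the logarithmic derivative of a Borcherds product. In general we obtain the two properties on two different spaces.

The periods are controlled on the quotient $X=\Gamma\backslash\DD$ of the period domain. After adding a large definite lattice to $L$, we have $H^{2h-1}(X,\BC)=0$. Then any closed form with integral residues has rational periods.

The Hodge filtration is controlled on $B$. The manifold $X$ is in general not K\"ahler, so Hodge theory does not provide a form in $F^h$ there. We construct a form as a theta lift of $f$. It fails to lie in $F^h$ by one explicit term, which Griffiths transversality kills on $B$.

\subsection{Why work on the total space of $N$?}
Hodge loci often have excess dimension, and on an open base the Deligne class depends on growth at the boundary. We treat both difficulties together by replacing the zeros of the sections $\sigma_x$ by their graphs in $N$. The graphs always have the right codimension. They are joined to the normal cone of the Hodge locus by the rays $\lambda\sigma_x$, $\lambda\geq1$. The rays form a definable family, so o-minimality bounds their volumes. No estimate for singular Green currents near the boundary is needed.

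\subsection{Relationship to earlier work}
The Betti version of Theorem \ref{main} is due to Kudla--Millson \cite{KM} and, for period domains, to Garcia \cite{Ga}. For moduli of abelian varieties see \cite{GL,GGI}.

Modularity in Chow groups is known for Shimura varieties whose genus one cycles are divisors. For orthogonal groups this is due to Borcherds \cite{Bor}, Zhang \cite{Zh}, Yuan--Zhang--Zhang \cite{YZZ} and Bruinier--Raum \cite{BR}. For signature $(p,1)$ see Raum \cite{Ra}. For unitary groups of general signature it is listed as an open problem in \cite{GT}.

The closest results to ours are those of Kudla \cite{Ku} and Maeda \cite{Ma}. For Shimura varieties of signature $(n,2)$ at several real places, they deduce modularity in Chow groups from the Beilinson--Bloch conjecture. To do so they enlarge the quadratic space until an odd cohomology group of a larger Shimura variety vanishes. We borrow this device, and apply it to a space which is not algebraic. Our use of Stokes' theorem on the modular curve follows Bruinier--Funke \cite{BF}. The link between theta series and Thom or Green forms of holomorphic sections comes from \cite{Ga,GS}. The passage from genus one to genus $g$ is the argument of \cite{Zh,BR}.

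The starting point for this article was the refinement of Kudla--Millson theory by Kallal--Venkatesh \cite{KV}, which rests on Kallal's Fourier expansion principle \cite{Ka}. They ask whether modularity persists for torsion classes, which rational cohomology does not see. We ask the same question for the intermediate Jacobian. We do not use their results, but the two questions meet in the constant $e$; see the remark in Section \ref{genusone}.

\subsection{Applications, and what is not proved}
The theorems apply in the following situations, after a choice of level structure.
\begin{enumerate}
\item The primitive cohomology, in any even degree, of a smooth projective family of any dimension. In degree two, the $Z(n,\mu)$ are the virtual Noether--Lefschetz cycles.
\item The Shimura variety of a Hermitian lattice of signature $(p,q)$ over an imaginary quadratic field. Here $h=q$, and the $Z(n,\mu)$ are Kudla's special cycles of codimension $q$.
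\item The local system $\mathrm{Hom}(H_1A,H_1A')$, for polarized abelian schemes $A,A'$ over $B$. Here $Z(n,\mu)$ parametrizes homomorphisms of given Rosati norm.
\end{enumerate}
Let $M_g$ be the space of modular forms in Theorem \ref{main}. A linear functional on the span of the classes $\cl\,Z(T,\mu)$ is determined by its generating series, so we obtain the following.

\begin{corollary}
The classes $\cl\,Z(T,\mu)$ span a $\BQ$-vector space of dimension at most $\dim M_g$. In particular, if $B$ is projective, the homologically trivial combinations of the $Z(T,\mu)$ map to a subgroup of rank at most $\dim M_g$ in the intermediate Jacobian. If $\cl$ is injective on the $\BQ$-span of the $Z(T,\mu)$, then the generating series is modular in $\CH^{gh}(B)_\BQ$.
\end{corollary}

The Beilinson--Bloch conjecture predicts this injectivity when $B$ is projective and both $B$ and the cycles are defined over $\overline\BQ$. We do not prove unconditional modularity in Chow groups for $h\geq2$.

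\subsection{Outline of this article}
Section \ref{notation} fixes notation. Section \ref{boundary} contains the estimates at the boundary, and Section \ref{loci} defines the cycles. Section \ref{AJ} gives a criterion for a Deligne class to vanish. Section \ref{theta} constructs the theta lift, and Section \ref{periods} determines its periods. Theorems \ref{integral} and \ref{main} are proved in Sections \ref{genusone} and \ref{higher}. The appendix proves the vanishing of $H^{2h-1}(X,\BC)$.

\section{Notation}\label{notation}
\begin{itemize}
\item $V=L\otimes\BR$ has signature $(r,2s)$. The negative index is even by Hodge symmetry, and $s\leq h$. We put $G=\SO_0(V)$.
\item $\|\cdot\|$ is the Hodge norm, on $\VV$ and on $N$. Decomposing a real vector into Hodge types gives
\begin{equation}\label{norm}
\|x\|^2\leq2Q(x)+4\|\sigma_x\|^2.
\end{equation}
\item $\DD$ is a component of the period domain; it is homogeneous under $G$. The objects $N$ and $\sigma_x$ exist on $\DD$ and are $G$-equivariant there.
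\item $\Gamma\subset G$ is a neat normal subgroup of finite index in $\mathrm O(L)$ acting trivially on $L^\vee/L$. We put $X=\Gamma\backslash\DD$, and write $N_X$ for the bundle on $X$.
\item $N$ also denotes the total space. Forms on the base are pulled back to $N$ without mention.
\item A form lies in $F^p$ if all its components have holomorphic degree at least $p$. We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and suppress the powers of $2\pi i$ in Tate twists.
\item Chains are locally finite, have integer coefficients, and are regarded as currents. An $L^1_{\rm loc}$ form $\Xi$ is the current $\theta\mapsto\int\Xi\wedge\theta$.
\item \emph{Definable} means definable in $\BR_{\rm an,exp}$.
\end{itemize}

\section{Estimates at the boundary}\label{boundary}

In this section the monodromy lies in $\Gamma$. Choose a smooth projective compactification $\bar B$ whose boundary $D$ has simple normal crossings. The local monodromies are unipotent, because $\Gamma$ is neat. By the nilpotent orbit theorem \cite{Sch}, the $F^p$ extend to subbundles of the canonical extension of $\VV$. So $N$ extends to a bundle $\bar N$ on $\bar B$.

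In a polydisc where $D=\{t_1\cdots t_k=0\}$, write $t_j=e^{2\pi iz_j}$ for $j\leq k$ and $t_j=z_j$ for $j>k$. The variety $B$ is covered by finitely many \emph{sectors}
\[0\leq\operatorname{Re}z_j\leq1,\quad\operatorname{Im}z_j\geq1\quad(j\leq k),\qquad|z_j|\leq\tfrac12\quad(j>k).\]
Using norms of the canonical sections of the boundary components, choose a smooth function $y\geq1$ on $B$ which on each sector differs from $\sum_{j\leq k}\operatorname{Im}z_j$ by a function smooth on $\bar B$. A function or form on $B$ is \emph{moderate} if, on each sector, its coefficients in the coordinates $z$ are $O(y^M)$ for some $M$.

\begin{lemma}\label{moderate}
On a sector, the period map has bounded differential for an invariant metric on $\DD$. Consider the matrix of the Hodge metric in a flat frame of $\VV$, or in an algebraic frame of $\bar N$. This matrix and its inverse are definable, and they are moderate together with all their derivatives.
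\end{lemma}
\begin{proof}
The period map $\Phi$ is Lipschitz for the Poincar\'e metric \cite{Sch}. This gives the first claim. It also shows that $\Phi(z)$ is at distance $O(\log y)+O(1)$ from a base point $o$. So $\Phi(z)=u\cdot o$ with $u\in G$ and $u,u^{-1}=O(y^M)$. On a ball of fixed radius about $z$, the holomorphic map $u^{-1}\Phi$ takes values in a fixed coordinate ball. Cauchy's inequalities now give the bounds in a flat frame.

A frame of the canonical extension differs from a flat frame by a unipotent matrix polynomial in $z$, times a matrix holomorphic and invertible across $D$. This gives the bounds for the quotient $\bar N$. It also gives definability, as in \cite{BKT}.
\end{proof}

Gram--Schmidt orthonormalization gives a definable unitary frame of $N$ on each sector, with moderate connection and curvature forms. Let $w$ be the corresponding fiber coordinates. We measure coefficients and volumes on $N$ in the Euclidean coordinates $(z,w)$.

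\begin{definition}
A smooth form on $N$ is \emph{small} if it is supported in a region $\|w\|\leq Cy^M$, and the coefficients of the form and of its differential are $O(e^{-y})$. A chain in $N$ is \emph{tempered} if, over each sector, its volume in the region $y+\|w\|\leq a$ is bounded by a polynomial in $a$.
\end{definition}

Small forms are integrable over tempered chains. If $\Sigma$ and $\partial\Sigma$ are tempered and $\theta$ is small, then
\begin{equation}\label{stokes}
\int_\Sigma d\theta=\int_{\partial\Sigma}\theta.
\end{equation}
To see this, multiply $\theta$ by a cutoff function of $y/a$, and let $a\to\infty$.

\begin{lemma}\label{volume}
In a definable family of subsets of $\BR^n$ of dimension at most $k$, the $k$-dimensional volume inside a ball of radius $a$ is $O(a^k)$, uniformly in the family. In particular, semialgebraic chains in $N$ are tempered.
\end{lemma}
\begin{proof}
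By the area formula, the volume is at most the sum, over the coordinate projections to $\BR^k$, of the integral of the number of isolated points in a fiber. These numbers are uniformly bounded, by o-minimality.
\end{proof}

\section{Hodge loci and their virtual classes}\label{loci}

\subsection{Definition of the classes}
The tuples $x\in\mu+L^g$ with Gram matrix $2T$ form a covering space of $B$, in general of infinite degree. Let $\mathcal Z(T,\mu)$ be the zero scheme of $\sigma_x\in N^g$ on this covering space. It is empty unless $T\geq0$.

By Cattani--Deligne--Kaplan \cite[Theorem 1.1]{CDK}, the underlying reduced space is algebraic and finite over $B$. Its part over a sector therefore has finitely many components, so only finitely many $x$ occur there. Flat frames are definable on sectors; for arbitrary monodromy this follows from Section \ref{boundary} on a finite cover. Hence $(b,x)\mapsto x$ embeds $\mathcal Z(T,\mu)$ as a closed definable analytic subspace of $\VV^g$.

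By o-minimal GAGA \cite{BBT}, algebraic coherent sheaves form a full subcategory of definable coherent sheaves, closed under subobjects. So $\mathcal Z(T,\mu)$ is a scheme, finite and unramified over $B$. For the same reason, the surjection from $(N^\vee)^g$ onto its conormal sheaf, defined by $\sigma$, is algebraic. The normal cone is thus an algebraic subcone of $N^g|_{\mathcal Z(T,\mu)}$, of pure dimension $d$.

The virtual class $[\mathcal Z(T,\mu)]^{\rm vir}$ is the intersection of this cone with the zero section, and $Z(T,\mu)$ is its pushforward to $B$. Equivalently, let $C(T,\mu)$ be the pushforward of the cycle of the cone to $N^g$. Then
\begin{equation}\label{cone}
Z(T,\mu)=0^*[C(T,\mu)],
\end{equation}
where $0$ is the zero section.

\subsection{Graphs and rays}
Let $g=1$, and let the monodromy lie in $\Gamma$. Locally on $B$, define chains in $N$ by
\[Y(n,\mu)=\sum_x(\sigma_x)_*[B],\qquad R(n,\mu)=\sum_x\big((\lambda,b)\mapsto\lambda\sigma_x(b)\big)_*\big[[1,\infty)\times B\big].\]
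The sums run over $x\in\mu+L$ with $Q(x)=n$. They are locally finite by \eqref{norm}, and invariant under monodromy.

\begin{lemma}\label{rays}
The chains $Y(n,\mu)$, $R(n,\mu)$ and $C(n,\mu)$ are tempered, and
\[\partial R(n,\mu)=C(n,\mu)-Y(n,\mu).\]
\end{lemma}
\begin{proof}
For fixed $x$, the closure of $\{(t^{-1}\sigma_x(b),t):t\neq0\}$ in $N\times\BC$ is the deformation to the normal cone \cite[Remark 5.1.1]{Fu}. Its fibers at $t=1$ and $t=0$ are the graph and the cone. The part over $t\in[0,1]$ projects onto the ray, which gives the boundary formula.

Suppose the graph or the ray of $x$ meets the region $y+\|w\|\leq a$ over a sector. At some point with $y\leq a$ we then have $\|x\|^2\leq2n+4a^2$, by \eqref{norm}. By Lemma \ref{moderate}, the number of such lattice vectors is polynomial in $a$. The graphs and the rays form definable families parametrized by $x\in V$, so Lemma \ref{volume} applies to them. It also applies to the algebraic cycle $C(n,\mu)$.
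\end{proof}

\section{A criterion for the vanishing of a Deligne class}\label{AJ}

We continue to assume that the monodromy lies in $\Gamma$.

\subsection{Thom forms}
For a Hermitian holomorphic bundle $N$ of rank $h$, Bott and Chern construct an $(h-1,h-1)$-form $\psi$ on the complement of the zero section \cite{BC}; see also \cite[\S3]{BGS}. It is a universal expression in the tautological section, its covariant derivative and the curvature. It is invariant under rotation of the fibers. Both $\psi$ and $d^c\psi$ are locally integrable, and
\[dd^c\psi+\delta_0=c_h(N),\]
where $\delta_0$ is the current of the zero section and $c_h(N)$ is the Chern form.

Fix $0<\epsilon<1$ such that $2\epsilon^2<|Q(x)|$ for every $x\in L^\vee$ with $Q(x)\neq0$. Let $\chi$ be a smooth function of $\|w\|$ which is $0$ near $0$ and $1$ for $\|w\|\geq\epsilon$. Put
\[U=c_h(N)-dd^c(\chi\psi),\qquad\phi=-d^c\big((1-\chi)\psi\big).\]
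Then $U$ is a smooth, closed, rotation invariant $(h,h)$-form with fiber integral $1$. Both forms are supported in $\|w\|\leq\epsilon$, and
\begin{equation}\label{phi}
d\phi=\delta_0-U.
\end{equation}
We use the Hodge metric. Then $U$ and $\phi$ are $G$-invariant over $\DD$ and compatible with pullback to $B$.

Write the radial vector field of $N$ as $\varrho=\varrho'+\varrho''$, with $\varrho'$ of type $(1,0)$ and $\varrho''$ of type $(0,1)$. Rotation is generated by $i(\varrho'-\varrho'')$. By Cartan's formula,
\begin{equation}\label{radial}
\iota_\varrho U=2\iota_{\varrho''}U+\iota_{\varrho'-\varrho''}U,\qquad\iota_{\varrho''}U\in F^h,\qquad d\,\iota_{\varrho'-\varrho''}U=0.
\end{equation}

We will twice use the following consequence of the Thom isomorphism. A closed $(2h-1)$-form on $N$ supported in a disc bundle has a primitive supported in a slightly larger disc bundle.

\subsection{Recap of the Abel--Jacobi map}
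Let $P$ be a smooth variety with a compactification $\bar P$ whose boundary $D_P$ has simple normal crossings. A \emph{test form} is a sum of smooth $(0,q)$-forms on $\bar P$ with values in $\Omega^p(\log D_P)(-D_P)$. The complex of test forms computes $H^\bullet_c(P,\BC)$ with its Hodge filtration. The forms compactly supported in $P$ are a quasi-isomorphic subcomplex.

Deligne--Beilinson cohomology is computed by integral chains together with the currents dual to test forms. In that description the class of a cycle $W$ is $(W,\delta_W,0)$; see \cite[\S1]{Ja}. Let $W$ have dimension $d$ and codimension $h$, and suppose $W=\partial\Sigma$ for a semialgebraic chain $\Sigma$. Then $\cl\,W$ lies in the subgroup
\begin{equation}\label{jac}
\frac{H^{2h-1}(P,\BC)}{F^h+H^{2h-1}(P,\BZ)}=\frac{\big(F^{d+1}H^{2d+1}_c(P,\BC)\big)^\vee}{H^{\rm BM}_{2d+1}(P,\BZ)}.
\end{equation}
It is represented, up to sign, by integration over $\Sigma$ of closed test forms in $F^{d+1}$.

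\subsection{The criterion}
Let $\mathscr T$ be the space of closed test forms on $B$ of degree $2d-2h+1$ lying in $F^{d-h+1}$. For each $\alpha\in\mathscr T$, fix a decomposition
\[\alpha=\alpha_c+d\beta,\]
with $\alpha_c$ compactly supported and $\beta$ a test form. On a sector, test forms have coefficients $O(|t_1\cdots t_k|)=O(e^{-2\pi y})$. So $U\wedge\alpha$ and $U\wedge\beta$ are small. Similarly, if $\eta$ is a $(2h-1)$-form on $B$ with $\eta$ and $d\eta$ moderate, then
\begin{equation}\label{parts}
\int_Bd\eta\wedge\beta=\int_B\eta\wedge d\beta.
\end{equation}

For a $(2d+1)$-chain $\Sigma$ in $N$ with tempered boundary, put
\[I_\alpha(\Sigma)=\int_\Sigma U\wedge\alpha_c+\int_{\partial\Sigma}U\wedge\beta.\]
The chain $\Sigma$ itself need not be tempered. If it is, \eqref{stokes} gives
\begin{equation}\label{Itemp}
I_\alpha(\Sigma)=\int_\Sigma U\wedge\alpha.
\end{equation}

\begin{proposition}\label{criterion}
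Let $W$ be an algebraic cycle of dimension $d$ on $N$. Suppose that $W=\partial\Sigma$, and that $I_\alpha(\Sigma)=0$ for all $\alpha\in\mathscr T$. Then $\cl(0^*[W])=0$ in $\HD^{2h}(B,\BZ(h))$.
\end{proposition}
\begin{proof}
Semialgebraic chains compute Borel--Moore homology, and $I_\alpha$ vanishes on boundaries. So we may assume that $\Sigma$ is semialgebraic, hence tempered.

Let $k$ be the Hodge metric on $N$. Choose a smooth metric $k'$ on $\bar N$, with Thom form $U'$. On $N\times\BP^1$, use the metric $(1-\kappa(u))k+\kappa(u)k'$. Here $\kappa:\BP^1\to[0,1]$ is smooth, equal to $0$ near $u=0$ and to $1$ near $u=\infty$. Let $\widetilde U$ be the Thom form of this metric. By the Poincar\'e--Lelong formula, for the appropriate sign, the smooth form
\[\gamma=\pm\frac1{2\pi i}\int_{\BP^1}\frac{du}u\wedge\widetilde U\]
satisfies $d\gamma=U'-U$. It has type $(h,h-1)$. By Lemma \ref{moderate}, $\gamma\wedge\alpha$ is small. This form lies in $F^{d+1}$, so it restricts to zero on $W$. Thus \eqref{stokes} and \eqref{Itemp} give
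\[\int_\Sigma U'\wedge\alpha=I_\alpha(\Sigma)+\int_W\gamma\wedge\alpha=0.\]

The forms $U'\wedge\alpha$ are test forms in $F^{d+1}$ on the projective completion of $\bar N$. They represent all of $F^{d+1}H_c^{2d+1}(N,\BC)$, because the Thom isomorphism respects mixed Hodge structures. Hence $\cl\,W=0$ by \eqref{jac}. Now pull back along the zero section.
\end{proof}

\begin{lemma}\label{rayzero}
$I_\alpha(R(n,\mu))=0$ for all $\alpha\in\mathscr T$.
\end{lemma}
\begin{proof}
By Lemma \ref{rays} and \eqref{Itemp},
\[I_\alpha(R(n,\mu))=\int_1^\infty\frac{d\lambda}\lambda\int_B\Big(\sum_x\sigma_{\lambda x}^*\iota_\varrho U\Big)\wedge\alpha.\]
Fix $\lambda$ and substitute \eqref{radial}. The term $2\iota_{\varrho''}U$ contributes zero, since $F^h\wedge F^{d-h+1}=0$ on $B$.

The other term gives the closed moderate form $\zeta=\sum_x\sigma_{\lambda x}^*\iota_{\varrho'-\varrho''}U$. The form $\iota_{\varrho'-\varrho''}U$ has a primitive supported in a disc bundle. The sum of the pullbacks of this primitive is locally finite, so $\zeta$ is exact. Hence $\int\zeta\wedge\alpha_c=0$. Finally $\int\zeta\wedge d\beta=0$ by \eqref{parts}.
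\end{proof}

\section{A theta lift on the period domain}\label{theta}

Fix $f$ as in Theorem \ref{integral}. Define the cycle
\[Y_f=\sum_{n\geq0}\sum_\mu c(-n,\mu)Y(n,\mu),\]
and define $R_f$ and $C_f$ in the same way. These are finite sums. The cycle $Y_f$ is also defined in $N_X$. On $X$, put
\[\omega_f=\sum_{x\in L^\vee}c(-Q(x),x)\,\sigma_x^*U.\]
The vectors with $Q(x)<0$ do not contribute, by \eqref{norm} and the choice of $\epsilon$. So $\omega_f$ is the pushforward to the base of the restriction of $U$ to $Y_f$.

\begin{proposition}\label{lift}
There is a smooth form $\eta_f$ on $X$ with $d\eta_f=\omega_f$, whose pullback along any period map $B\to X$ is moderate and lies in $F^h$.
\end{proposition}

\subsection{Recap of indefinite theta series}
Let $\mathscr S$ be the space of functions $A$ on $V$ such that $e^{-2\pi Q}A$ is a Schwartz function. Let $\mathsf E$ be the Euler operator on $V$. Let $\square=\sum_j\partial_{e_j}\partial_{e^j}$, where $(e_j)$ and $(e^j)$ are dual bases. Put
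\[\mathsf H=\mathsf E-\square/4\pi.\]
On the Schwartz space, $\mathsf H$ becomes $2\pi Q-\square/4\pi-m/2$. This operator is diagonal in the Hermite basis, with integer eigenvalues. So $t\mapsto e^{it\mathsf H}$ is a smooth action of $\BR/2\pi\BZ$ on $\mathscr S$, commuting with $G$.

For $A\in\mathscr S$ and $\tau=u+iv$, put
\[\vartheta(\tau;A)=\sum_{x\in L^\vee}A(\sqrt v\,x)\,q^{Q(x)}\mathfrak e_{x+L}.\]
If $\mathsf HA=0$, then $\vartheta(\tau;A)$ transforms with weight $m/2$ and type $\rho_{L,1}$ \cite{Sh,Vi}.

\subsection{The role of transversality}
Call a $(2h-1)$-form on $\DD$ \emph{admissible} if it is the sum of a form in $F^h$ and a form vanishing on the horizontal distribution. Let $\mathscr A$ be the space of $G$-invariant families $x\mapsto A(x)$ of admissible forms whose coefficients lie in $\mathscr S$. Admissibility is a linear condition at each point of $\DD$, independent of $x$. So $\mathsf E$ and $e^{it\mathsf H}$ preserve $\mathscr A$. They also commute with $d$.

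Put $\varphi(x)=\sigma_x^*U$. At a point of $\DD$, its coefficients and their derivatives have polynomial growth in $x$, and are supported in $\|\sigma_x\|\leq\epsilon$. They lie in $\mathscr S$ by \eqref{norm}. The same holds for the forms in the next proof.

\begin{lemma}\label{heat}
The families $\mathsf E\varphi$ and $\square\varphi$ lie in $d\mathscr A$.
\end{lemma}
\begin{proof}
By \eqref{radial}, $\mathsf E\varphi=\sigma_x^*\Lie_\varrho U=d\,\sigma_x^*(2\iota_{\varrho''}U)$. This proves the first claim.

Let $S_j$ and $S^j$ be the holomorphic vertical vector fields on $N$ given by translation by $\sigma_{e_j}$ and $\sigma_{e^j}$. These fields and their conjugates commute, and their Lie derivatives preserve types. We have $\partial_{e_j}\varphi=\sigma_x^*(\Lie_{S_j}+\Lie_{\bar S_j})U$. Since $U$ is closed, Cartan's formula gives
\[\square\varphi=d\,\sigma_x^*\sum_j\Big(\iota_{S_j}\Lie_{S^j}U+\iota_{\bar S_j}\big(2\Lie_{S^j}+\Lie_{\bar S^j}\big)U\Big).\]
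The primitive is independent of the basis, hence $G$-invariant. The terms containing $\iota_{\bar S_j}$ have type $(h,h-1)$.

For the remaining term, choose a local holomorphic frame $f_1,\dots,f_h$ of $F^1$. It gives fiber coordinates on $N=(F^1)^\vee$, with coordinate fields $\partial_a$. Write $\iota_a=\iota_{\partial_a}$. Then
\[S_j=\sum_a(e_j,f_a)\partial_a,\qquad\Lie_{S^j}=\sum_b\Big((e^j,f_b)\Lie_{\partial_b}+(e^j,df_b)\wedge\iota_b\Big).\]
Therefore
\[\sum_j\iota_{S_j}\Lie_{S^j}U=\sum_{a,b}\Big((f_a,f_b)\,\iota_a\Lie_{\partial_b}U-(f_a,df_b)\wedge\iota_a\iota_bU\Big).\]
Now $(f_a,f_b)=0$, because $F^1$ is isotropic. Along a horizontal direction, $df_b$ takes values in $F^0=(F^1)^\perp$. So $(f_a,df_b)$ vanishes on the horizontal distribution, and the primitive is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Let $\varphi_0=\frac1{2\pi}\int_0^{2\pi}e^{it\mathsf H}\varphi\,dt$, so that $\mathsf H\varphi_0=0$. We have
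\[e^{it\mathsf H}\varphi-\varphi=i\int_0^te^{it'\mathsf H}\mathsf H\varphi\,dt',\]
which lies in $d\mathscr A$ by Lemma \ref{heat}. Averaging gives $\varphi=\varphi_0+dA_1$ with $A_1\in\mathscr A$. Applying $\mathsf E$ and using the lemma again, we get $\mathsf E\varphi_0=dA_2$ with $A_2\in\mathscr A$.

The one-form $\langle f,\vartheta(\tau;\varphi_0)\rangle\,d\tau$ is invariant under $\mathrm{SL}_2(\BZ)$, and
\[\partial_{\bar\tau}\vartheta(\tau;\varphi_0)=\frac i{4v}\vartheta(\tau;\mathsf E\varphi_0).\]
Apply Stokes' theorem to the part $\mathcal F$ of the standard fundamental domain where $v\leq1$. This gives
\[\int_0^1\langle f,\vartheta(\,\cdot\,;\varphi_0)\rangle(u+i)\,du=\int_{\mathcal F}\langle f,\vartheta(\tau;\mathsf E\varphi_0)\rangle\frac{du\,dv}{2v}.\]
On the other hand, $\omega_f=\int_0^1\langle f,\vartheta(\,\cdot\,;\varphi)\rangle(u+i)\,du$. Hence $\omega_f=d\eta_f$, where
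\[\eta_f=\int_0^1\langle f,\vartheta(\,\cdot\,;A_1)\rangle(u+i)\,du+\int_{\mathcal F}\langle f,\vartheta(\tau;A_2)\rangle\frac{du\,dv}{2v}.\]

This form is smooth, $\Gamma$-invariant and admissible. Period maps are holomorphic and horizontal, so its pullback to $B$ lies in $F^h$. The variable $\tau$ ranges over a compact set, and the $A_j$ are $G$-invariant. So the norm of $\eta_f$ at a point of $\DD$ is at most $C\sum_{x\in L^\vee}(1+\|x\|)^{-m-1}$. By Lemma \ref{moderate}, the pullback is moderate.
\end{proof}

\section{The periods of the theta lift}\label{periods}

In this section $r\geq6h$. Then $H^{2h-1}(X,\BC)=0$, by Proposition \ref{vanishing}. The group $H^{2h}(X,\BZ)$ is finitely generated, because $\Gamma$ is arithmetic. Let $e_0$ be the exponent of its torsion subgroup.

\begin{proposition}\label{chain}
For a period map $B\to X$, there is a chain $\Sigma_0$ in $N$ with $\partial\Sigma_0=e_0Y_f$ such that
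\[\int_{\Sigma_0}U\wedge\alpha_c=e_0\int_B\eta_f\wedge\alpha_c\]
for every closed compactly supported form $\alpha_c$ on $B$ of degree $2d-2h+1$.
\end{proposition}
\begin{proof}
\emph{Step 1: a form with residue $Y_f$.} Let $(w,w')$ denote a point of $N_X\times_XN_X$. Define
\[K(w,w')=\phi(w'-w)+\int_0^1\iota_{\partial_t}U(w'-tw)\,dt,\]
where the arguments indicate pullbacks. This is a locally integrable form, smooth off the diagonal, and supported in $\|w'\|\leq\|w\|+1$. By \eqref{phi} and the homotopy formula,
\begin{equation}\label{K}
dK=\delta_{\{w=w'\}}-U(w').
\end{equation}
On $N_X$, put
\[\Xi=\eta_f+\sum_{x\in L^\vee,\ Q(x)\geq0}c(-Q(x),x)\,K(w,\sigma_x).\]
The sum is locally finite by \eqref{norm}. By \eqref{K} and Proposition \ref{lift}, $d\Xi=\delta_{Y_f}$. The same formula and the same identity hold over $B$.

\emph{Step 2: its periods.} Let $|Y|\subset N_X$ be the union of the graphs that occur. It is an analytic subset of codimension $h$, and $\Xi$ is smooth and closed on its complement. Consider the exact sequence
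\[H^{2h-1}(X)\to H^{2h-1}(N_X\smallsetminus|Y|)\to H^{2h}_{|Y|}(N_X)\to H^{2h}(X).\]
The residue of $[\Xi]$ is the integral cycle $Y_f$. So the class of $Y_f$ in $H^{2h}(X,\BZ)$ is torsion, and $e_0Y_f$ is the residue of an integral class. Since $H^{2h-1}(X,\BC)=0$, that class equals $e_0[\Xi]$ over $\BC$.

\emph{Step 3: the chain.} Pull this integral class back to $N\smallsetminus|Y|$ over $B$. By Poincar\'e duality, it is given by a chain $\Sigma_0$ with boundary in $|Y|$. Its boundary is the residue $e_0Y_f$, and
\begin{equation}\label{dual}
\int_{\Sigma_0}\theta=e_0\int_N\Xi\wedge\theta
\end{equation}
for closed $(2d+1)$-forms $\theta$ compactly supported away from $|Y|$.

Equation \eqref{dual} also holds for $\theta=d\theta'$ with $\theta'$ compactly supported in $N$, since both sides are then $e_0\int_{Y_f}\theta'$. We have $H_c^{2d+1}(|Y|)=0$, so every closed compactly supported $\theta$ is a sum of forms of these two kinds. Thus \eqref{dual} holds for $\theta=U\wedge\alpha_c$.

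\emph{Step 4: integration over the fibers.} Let $K'(w')$ be the fiber integral of $K(w,w')\wedge U(w)$ in the variable $w$. Then
\[\int_N\Xi\wedge U\wedge\alpha_c=\int_B\eta_f\wedge\alpha_c+\int_B\Big(\sum_{Q(x)\geq0}c(-Q(x),x)\,\sigma_x^*K'\Big)\wedge\alpha_c.\]
The form $K'$ is smooth, because the singular part of $K$ enters through a convolution with $U$. It has degree $2h-1$ and is supported in $\|w'\|\leq2$. By \eqref{K}, $dK'=U-U=0$. So $K'$ has a primitive supported in a disc bundle. The sum in parentheses is therefore exact, and the last integral vanishes.
\end{proof}

\section{Modularity in genus one}\label{genusone}

\begin{proof}[Proof of Theorem \ref{integral}]
We may assume that $B$ is connected. Suppose first that $r\geq6h$ and that the monodromy lies in $\Gamma$. Let $\Sigma_0$ be as in Proposition \ref{chain}, and let $\alpha\in\mathscr T$. Using Proposition \ref{lift} and \eqref{parts}, we find
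\[I_\alpha(\Sigma_0)=e_0\int_B\big(\eta_f\wedge\alpha_c+\omega_f\wedge\beta\big)=e_0\int_B\eta_f\wedge\alpha=0.\]
The last equality holds because $\eta_f\wedge\alpha\in F^{d+1}=0$.

Put $\Sigma=\Sigma_0+e_0R_f$. By Lemma \ref{rays}, $\partial\Sigma=e_0C_f$. By Lemma \ref{rayzero}, $I_\alpha(\Sigma)=0$. Proposition \ref{criterion} and \eqref{cone} now give the theorem with $e=e_0$. The period domain has finitely many components, and we take a common multiple of their constants.

For arbitrary monodromy, pass to the finite \'etale cover of $B$ with group $\mathrm O(L)/\Gamma$. The classes $Z(n,\mu)$ are compatible with \'etale pullback. Pushing forward again multiplies $e$ by $[\mathrm O(L):\Gamma]$.

It remains to remove the condition on $r$. Write $\Theta=\sum\cl\,Z(n,\mu)q^n\mathfrak e_\mu$. Let $\Lambda$ be a positive definite even unimodular lattice of rank $24h$, regarded as a constant variation of type $(0,0)$. The generating series for $L\oplus\Lambda$ is $\Theta\cdot\vartheta_\Lambda$, where $\vartheta_\Lambda$ is the theta series of $\Lambda$. Apply the case already proved to $L\oplus\Lambda$ and $f/\Delta^h$, where $\Delta$ is the discriminant. We find that the constant term of $\langle f,\Theta\rangle\vartheta_\Lambda/\Delta^h$ is killed by an integer independent of $B$ and $f$. Finally,
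\[720^h\Delta^h=(\vartheta_{E_8^3}-\vartheta_{\rm Leech})^h\]
is an integral combination of such series $\vartheta_\Lambda$.
\end{proof}

\begin{remark}
When $r\geq6h$ and the monodromy lies in $\Gamma$, the proof uses only that $e_0$ kills the class of $Y_f$ in $H^{2h}(X,\BZ)$. So the order of the Deligne class divides the order of this topological class. In weight two, the latter is the pullback of a combination of Kudla--Millson classes in $H^{2h}(\Gamma,\BZ)$. Integral modularity theorems in group cohomology, of the kind studied in \cite{KV}, therefore pass to integral Deligne cohomology.
\end{remark}

\begin{proof}[Proof of Theorem \ref{main} for $g=1$]
We use Borcherds's duality theorem \cite[Theorem 3.1]{Bor}. Consider a formal series $\sum_{n\geq0}a(n,\mu)q^n\mathfrak e_\mu$, with $n\in Q(\mu)+\BZ$ and $a(n,\mu)=a(n,-\mu)$. It lies in $M_1$ if and only if $\sum c(-n,\mu)a(n,\mu)=0$ for every weakly holomorphic $f$ of weight $2-m/2$ and type $\rho_{L,1}^*$. By McGraw \cite{Mc}, the space of these $f$ is spanned by forms with integer coefficients. Now apply Theorem \ref{integral}.
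\end{proof}

\section{Modularity in higher genus}\label{higher}

We use the following theorem of Bruinier--Raum \cite{BR}. Let $g\geq2$, and let $\sum_{T\geq0}a(T)q^T$ be a formal series with values in $\rho_{L,g}$. It is a Siegel modular form of weight $m/2$ if it satisfies two conditions:
\begin{enumerate}
\item[(a)] It has the symmetry of such a form under $\mathrm{GL}_g(\BZ)$.
\item[(b)] For every lower right block $T'$ of size $g-1$, the coefficient of $q^{T'}$ is a holomorphic Jacobi form of weight $m/2$ and index $T'$, for the restriction of $\rho_{L,g}$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main} for $g\geq2$]
Since $L$ has even negative index, (a) follows from the identity
\[Z({}^tuTu,\mu u)=Z(T,\mu),\qquad u\in\mathrm{GL}_g(\BZ).\]
This identity holds because $x\mapsto xu$ identifies the two Hodge loci, and identifies their cones under an automorphism of $N^g$.

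For (b), fix $T'$ and $\mu'\in(L^\vee/L)^{g-1}$, and put $\mathcal Z'=\mathcal Z(T',\mu')$. By resolution of singularities, we can write
\[[\mathcal Z']^{\rm vir}=\sum_ja_j\,(p_j)_*[B_j],\]
with $p_j:B_j\to\mathcal Z'$ projective, and $B_j$ smooth and connected of dimension $d-(g-1)h$.

The scheme $\mathcal Z(n,\mu_1)\times_B\mathcal Z'$ is the disjoint union of the $\mathcal Z(T,(\mu_1,\mu'))$ for which $T$ has diagonal blocks $n$ and $T'$. Its virtual class is obtained from $[\mathcal Z']^{\rm vir}$ by virtual pullback along $\mathcal Z(n,\mu_1)\to B$. Virtual pullback commutes with proper pushforward and with base change \cite[\S4]{Man}. So the coefficient in (b) is a linear combination of series formed from the genus one Hodge loci on the $B_j$. These are evaluated by the functionals
\[\ell_j:\HD^{2h}(B_j,\BQ(h))\to\HD^{2gh}(B,\BQ(gh))\xrightarrow{\ \ell\ }\BC,\]
where the first arrow is the Gysin map, which is compatible with cycle classes \cite{Ja}.

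On $B_j$ there is a tautological tuple $x'$ of Hodge classes. Let $\Lambda$ be the intersection of $L$ with their rational span. It is positive definite and of type $(0,0)$. Let $M$ be its orthogonal complement in $L$. A monodromy transformation $\gamma$ fixes $\Lambda$, so $(\gamma-1)L^\vee\subset M$. Since $L^\vee\to M^\vee$ is surjective, $\gamma$ is trivial on $M^\vee/M$. Thus $M$ gives a variation of type $M$ on $B_j$, with the same bundle $N$.

The section $\sigma_x$ depends only on the projection of $x$ to $M^\vee$. Hence the contribution of $B_j$ is
\[\sum_{(\lambda,\nu)\in L^\vee/(\Lambda\oplus M)}\Big(\sum_{x\in\lambda+\Lambda}q^{Q(x)}e^{2\pi i\,z\cdot(x,x')}\Big)\Big(\sum_{n\geq0}\ell_j\big(\cl\,Z_M(n,\nu)\big)q^n\Big)\,\mathfrak e_{(\lambda+\nu,\,\mu')}.\]
Here $z\in\BC^{g-1}$ is the Jacobi variable, and $(\lambda,\nu)$ is regarded as an element of $\Lambda^\vee/\Lambda\oplus M^\vee/M$.

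The first factors are the components of the Jacobi theta series of $\Lambda$, of weight $\frac12\operatorname{rank}\Lambda$ and index $T'$. By the case $g=1$, the second factors are the components of a modular form of weight $\frac12\operatorname{rank}M$ and type $\rho_{M,1}$. Summation over $L^\vee/(\Lambda\oplus M)$ is the usual intertwining map from $\rho_{\Lambda,1}\otimes\rho_{M,1}$ to $\rho_{L,1}$. So the sum is a Jacobi form of the required weight, index and type, as in \cite{Zh}. This proves (b).
\end{proof}

\appendix
\section{Odd cohomology of arithmetic quotients of period domains}

\begin{proposition}\label{vanishing}
If $r\geq6h$, then $H^{2h-1}(X,\BC)=0$.
\end{proposition}
\begin{proof}
Let $K=\SO(r)\times\SO(2s)$. The map $X\to\Gamma\backslash G/K$ is a fiber bundle with connected structure group. Its fiber is a product of flag varieties, which has no odd cohomology. It therefore suffices to show that $H^j(\Gamma,\BC)=0$ for odd $j<2h$. We may assume $s\geq1$.

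First we show that every class of degree $j$ has a square integrable closed representative. By Borel \cite[\S7]{Bo}, this holds under the following condition. For every weight $\nu$ of a maximal $\BQ$-split torus on $\bigwedge^{\leq j}\mathfrak n$, the difference $\rho-\nu$ is a strictly positive combination of the simple roots. Here $\mathfrak n$ is the nilradical of a minimal rational parabolic subalgebra, and $\rho$ is half the sum of its roots.

Let $t\leq2s$ be the rational rank. The root system has type $B_t$. The coordinates of $\rho$ are
\[m/2-i\geq r/2-s\geq2h\qquad(1\leq i\leq t),\]
and those of $\nu$ are at most $j<2h$. So the condition holds. On a complete manifold, a closed square integrable form is cohomologous to a square integrable harmonic form. By Borel--Garland \cite{BG}, it remains to see that no irreducible unitary representation of $G$ has $(\mathfrak g,K)$-cohomology in degree $j$.

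By Vogan--Zuckerman \cite{VZ}, the representations with cohomology are the modules $A_{\mathfrak q}$. Their Levi subgroups have the form
\[\prod_i\mathrm U(a_i,b_i)\times\SO_0(r-2a,2s-2b),\qquad a=\sum a_i,\quad b=\sum b_i.\]
The cohomology of $A_{\mathfrak q}$ is that of the compact dual of this subgroup, shifted by
\[R=rs-\sum a_ib_i-(r-2a)(s-b).\]
The compact dual is an equal rank homogeneous space, so it has only even cohomology. If $b=0$, then $R=2as$ is even. If $b\geq1$, we use $s\geq b$ and $a\leq r/2$ to get
\[R\geq rb+2as-3ab\geq(r-a)b\geq r/2>j.\]
In neither case is there cohomology in degree $j$.
\end{proof}

\end{document}
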